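\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[The discriminant term in Vojta's conjecture]{The discriminant term in Vojta's conjecture for algebraic points of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

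\begin{abstract}
Levin showed that Vojta's conjecture becomes false when the bound on the degree of the points is removed. He left open whether it can be repaired by multiplying the discriminant term by $\dim X$, as in Vojta's original formulation, or by some other function of the dimension. We prove that it cannot. For any prescribed coefficient, the inequality fails on a Zariski-dense set of algebraic points of a rational surface with $D=0$, and also of $\PP^3$ with $D$ a nonsingular surface. The examples come from a Golod--Shafarevich tower of curves over $\Q$.
\end{abstract}
\maketitle

\section{Introduction}

A large part of Diophantine geometry is governed by the following conjectural inequality of Vojta \cite{Vo,Vo2}.

\begin{conjecture}[Vojta's Conjecture]
\label{Vojta}
Fix a number field $k$ and a finite set $S$ of places of $k$ containing the archimedean places. Let $X$ be a nonsingular projective variety, $D$ a normal crossings divisor on $X$, and $A$ a big divisor on $X$, all defined over $k$. For each $\epsilon>0$ and each $r\geq 1$ there is a Zariski-closed set $Z\subsetneq X$ outside of which the points $P\in X(\kbar)$ with $[k(P):k]\leq r$ satisfy
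\begin{equation*}
m_{D,S}(P)+h_{K_X}(P)\leq d(P)+\epsilon h_A(P)+O(1).
\end{equation*}
\end{conjecture}

As usual, $K_X$ is a canonical divisor, the heights and the proximity function $m_{D,S}$ are absolute and logarithmic, and $d(P)$ is the logarithm of the root discriminant of the field $k(P)$. Varieties are geometrically irreducible. For the basic properties of these functions, see \cite{Vo}.

The question of whether the bound on the degree can be removed goes back to \cite[p.~64]{Vo}. For curves over function fields of characteristic zero it can, by theorems of McQuillan \cite{McQ} and Yamanoi \cite{Yam}. Levin \cite{Lev} showed that on certain elliptic surfaces it cannot, because the exceptional set $Z$ is forced to grow with $r$. However, the first version of the conjecture \cite{Vo} had $(\dim X)d(P)$ in place of $d(P)$, and Levin's examples are compatible with that inequality. This led him to suggest that the conjecture might still hold for all algebraic points with the coefficient $\dim X$, or with another function of the dimension. We state this possibility in a weak form, in which the bounded term may depend on the degree.

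\begin{conjecture}[Uniform Vojta Conjecture with function $f(n)$]
\label{uniform}
Let $k,S,X,D,A$ be as in Conjecture \ref{Vojta}. For each $\epsilon>0$ there are a Zariski-closed set $Z\subsetneq X$ and constants $c_1,c_2,\ldots$ such that every $P\in X(\kbar)\setminus Z$ satisfies
\begin{equation*}
m_{D,S}(P)+h_{K_X}(P)\leq f(\dim X)\,d(P)+\epsilon h_A(P)+c_{[k(P):k]}.
\end{equation*}
\end{conjecture}

Levin proved that Conjecture \ref{uniform} requires $f(2)\geq \frac32$. In the geometric analogue, where algebraic points are replaced by curves, Autissier, Chambert-Loir, and Gasbarri \cite{ACG} used Shimura varieties to show that the coefficient must be at least $\dim X$. They also showed that $\dim X$ suffices on compact quotients of bounded symmetric domains, so examples of that kind can go no further. We know of no example in the literature, arithmetic or geometric, that excludes the coefficient $\dim X$.

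We will show that no coefficient is large enough, and that the failure occurs in every birational class of dimension at least two.

\begin{theorem}
\label{blowup}
Let $Y$ be a nonsingular projective variety of dimension $n\geq 2$ over a number field $k$, and let $M>0$. There is a variety $X$, obtained from $Y$ by a finite sequence of blowups of closed points, with the following property. For any big divisor $A$ on $X$, any sufficiently small $\epsilon>0$, and any constants $c_1,c_2,\ldots$, the points $P\in X(\kbar)$ with
\begin{equation*}
h_{K_X}(P)>M\,d(P)+\epsilon h_A(P)+c_{[k(P):k]}
\end{equation*}
are Zariski-dense in $X$.
\end{theorem}

In dimension at least three we may instead leave the variety unchanged and choose the divisor. It is then not even necessary to take $\epsilon$ small.

\begin{theorem}
\label{divisor}
Let $X$ be a nonsingular projective variety of dimension $n\geq 3$ over a number field $k$. Let $S$ be the set of archimedean places of $k$, $A$ an ample divisor on $X$, and $M>0$. There is a nonsingular irreducible divisor $D$ on $X$, defined over $k$, such that for any constants $c_1,c_2,\ldots$, the points $P\in X(\kbar)\setminus D$ with
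\begin{equation*}
m_{D,S}(P)>M\,d(P)+M\,h_A(P)+c_{[k(P):k]}
\end{equation*}
are Zariski-dense in $X$.
\end{theorem}

Taking projective space in these theorems settles the question left open in \cite{Lev}.

\begin{corollary}
\label{cor}
Conjecture \ref{uniform} is false in every dimension $n\geq 2$, whatever the value of $f(n)$. It fails over $\Q$ for a rational variety with $D=0$, and when $n\geq 3$ it fails for $\PP^n$ with $D$ a nonsingular hypersurface.
\end{corollary}

For curves, a finite exceptional set can be absorbed into the constants, so Conjecture \ref{uniform} with $f(1)=1$ is the same as Conjecture \ref{Vojta}. Thus Corollary \ref{cor} cannot be extended to $n=1$ unless Vojta's Conjecture itself is false. Our results do not conflict with Conjecture \ref{Vojta} in any dimension.

Theorem \ref{blowup} has a geometric counterpart (Theorem \ref{geometric}). For every $M$ it gives a complex surface of general type containing curves $C$ for which $K_X.C-M(2g(C)-2)$ is arbitrarily large, where $g(C)$ is the geometric genus. This disproves the geometric form of Vojta's conjecture stated by Ciliberto and Roulleau \cite[Conj.~5.2]{CR}.

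The construction starts from an infinite tower of Galois covers of the $z$-line over $\Q$, with fixed ramification, in which the fiber over $z=0$ consists of rational points. Towers over $\Q$ with a completely split point were recently found by Chenal \cite{Che} and by Keller and Pagano \cite{KP}; Section \ref{stower} proves the variant we need. On a curve of degree $r$ in the tower, a N\'eron differential has $r$ Taylor expansions over $z=0$, and all of them have integer coefficients. In Section \ref{sseries} we use Bost's lower bound for the Faltings height to find infinitely many such differentials whose expansions are bounded on average. There are only finitely many integers of bounded size, so for each $\ell$, half of the expansions of each differential fall into a fixed finite set of classes modulo $z^\ell$. The graphs of the differentials therefore form a Zariski-dense family of curves, of genus and degree $O(r)$, each having $r/2$ branches that follow one of finitely many arcs to order $\ell$. Blowing up along these arcs adds $\ell r/2$ to the canonical degree and does not change the genus. Since $\ell$ is arbitrary, this defeats every coefficient.

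\section{A Tower of Curves with a Split Fiber}
\label{stower}

We use the coordinates $z$ and $t=1/z$ on $\PP^1$.

\begin{theorem}
\label{tower}
There are an integer $N\geq 3$, a set $T$ of $2N$ positive integers, and an infinite Galois extension $\cL$ of $\Q(z)$ contained in $\Q((z))$, such that:
\begin{enumerate}
\item $\cL/\Q(z)$ has ramification index $2$ at each point $t=a$, $a\in T$, and is unramified at all other points of $\PP^1$.
\item For every prime $p$, the field $\cL$ is contained in the subfield $\Frac \Z_p[[z]]$ of $\Q_p((z))$.
\end{enumerate}
\end{theorem}

We claim no novelty for the method of this section. The application of the Golod--Shafarevich inequality to arithmetic surfaces is due to Chenal \cite{Che} and Keller--Pagano \cite{KP}, and the use of a quotient of the fundamental group that comes from the reduction at $2$ appears in \cite{Che}. We give a proof in order to have precisely the properties above. It depends on the following result \cite[Th.~3.9.7]{NSW}.

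\begin{theorem}[Golod--Shafarevich]
\label{GS}
Let $\Gamma$ be a pro-$2$ group whose minimal number of generators is $N\geq 1$. If $\Gamma$ has a pro-$2$ presentation with $N$ generators and at most $N^2/4$ relations, then $\Gamma$ is infinite.
\end{theorem}

Let $N$ be a large integer, let $q$ be the power of $2$ with $N\leq q<2N$, and put
\begin{equation*}
T=\{j,\ j+8q \mid 1\leq j\leq N\}\subset [1,17N].
\end{equation*}
We view $T$ as a subset of $\PP^1$ through the coordinate $t$. Let $\Omega$ be the maximal pro-$2$ extension of $\Qbar(z)$ unramified outside $T$. Since $z=0$ is unramified, we may take $\Omega\subset\Qbar((z))$. The group $\Pi=\Gal(\Omega/\Qbar(z))$ is a free pro-$2$ group of rank $2N-1$.

For each prime $p$ fix an embedding $\Qbar\subset\C_p$. For $s\in|\C_p^*|$, let $\cT_s\subset \C_p[[z]]$ be the ring of series converging on the disc $|z|_p\leq s$. This is a principal ideal domain. Its primes are the elements $z-\alpha$ with $|\alpha|_p\leq s$, and its units have the form $c(1+w)$, where $c\in\C_p^*$ and $w$ has Gauss norm less than $1$. We call a Laurent series \emph{$p$-meromorphic} if it lies in $\Frac\cT_s$ for every $s<1$.

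\begin{lemma}
\label{odd}
If $p$ is odd, every element of $\Omega$ is $p$-meromorphic.
\end{lemma}

\begin{proof}
Fix $s<1$. Each finite Galois subextension of $\Omega/\Qbar(z)$ is a tower of quadratic extensions. So it suffices to show that if $E\subset E(\sqrt u)$ are finite subextensions with $E\subset\Frac\cT_s$, then $u$ is a square in $\Frac\cT_s$. No point of $T$ lies in the disc $|z|_p\leq s$. Hence each prime of $\cT_s$ induces on $E$ either the trivial valuation or a place unramified in $E(\sqrt u)$, and $u$ has even order at that prime. Thus $u=v^2c(1+w)$ with $v\in\C_p(z)$ and with $c,w$ as above. As $p$ is odd, the binomial series for $\sqrt{1+w}$ converges in $\cT_s$.
\end{proof}

For $p=2$ we must pass to a subfield. We construct it by Harbater's patching method \cite{Har}, in the rigid-analytic form of \cite[\S 8.4]{Ser}. Let $F$ be the pro-$2$ group $\langle g_1,\ldots,g_N\mid g_1^2,\ldots,g_N^2\rangle$.

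\begin{lemma}
\label{two}
There is a Galois subextension $\Omega'$ of $\Omega/\Qbar(z)$ with group $F$, all of whose elements are $2$-meromorphic. Its inertia groups over $t=j$ and $t=j+8q$ are conjugate to $\langle g_j\rangle$.
\end{lemma}

\begin{proof}
We work over $\C_2$. For $1\leq i<j\leq N$ we have $|i-j|_2>1/N\geq |q|_2$, so the closed discs $D_j=\{|t-j|_2\leq|q|_2\}$ are pairwise disjoint. Let $U$ be the complement in $\PP^1$ of the open discs $\{|t-j|_2<|q|_2\}$. Then $U$ is a connected affinoid containing the disc $|z|_2<1$, and $U,D_1,\ldots,D_N$ is an admissible covering of $\PP^1$. Let $V_j\to D_j$ be the connected double cover
\begin{equation*}
w^2=(t-j)(t-j-8q)=(t-j)^2\left(1-\frac{8q}{t-j}\right).
\end{equation*}
On $U\cap D_j$ we have $|8q/(t-j)|_2=|8|_2<|4|_2$. The binomial series therefore gives a section $s_j$ of $V_j$ over $U\cap D_j$.

Let $G$ be a finite quotient of $F$ in which every $g_j$ is nontrivial. Let $g_j$ act on $V_j$ by $w\mapsto -w$, and form the induced cover $G\times^{\langle g_j\rangle}V_j$ of $D_j$. Glue it to the trivial cover $G\times U$ over $U\cap D_j$ by the isomorphism $(\gamma,x)\mapsto[\gamma,s_j(x)]$. Doing so for all $j$ gives a nonsingular finite $G$-cover of $\PP^1$, which is algebraic by rigid GAGA. It is connected, because the sheets $\gamma\times U$ and $\gamma g_j\times U$ are joined by a copy of $V_j$, and the $g_j$ generate $G$. It is branched exactly over $T$, with the stated inertia groups. Restriction to the sheet $1\times U$ embeds its function field in $\C_2((z))$ as a field of $2$-meromorphic series.

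These embeddings are compatible with the surjections between the groups $G$. The union of the function fields is thus a Galois extension of $\C_2(z)$ with group $F$. The fundamental group of $\PP^1\setminus T$ is the same over $\Qbar$ and over $\C_2$, so this extension is generated by a subfield $\Omega'\subset\Omega$ with the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
The group $G_\Q=\Gal(\Qbar/\Q)$ acts on $\Omega$ through the coefficients of the series, and on $\Pi$ by conjugation. This is its usual action on the pro-$2$ fundamental group of $\PP^1\setminus T$ with base point $z=0$. The fixed field of the Frattini subgroup $\Phi(\Pi)$ is generated by the series $\sqrt{(1-az)/(1-bz)}$, $a,b\in T$, which have rational coefficients. So $G_\Q$ acts trivially on $\Pi/\Phi(\Pi)$, and consequently its image $I$ in $\Aut\Pi$ is a pro-$2$ group.

Let $S_0$ be the set of primes up to $17N$. If $p\notin S_0$, then $p$ is odd, and the points of $T$ and the base point remain distinct modulo $p$. By Grothendieck's specialization theorem \cite[Exp.~XIII, \S 2]{SGA}, the action of $G_\Q$ on $\Pi$ is unramified at $p$. The Frattini quotient of $I$ is therefore the Galois group of a subfield of $\Q(\sqrt{-1},\sqrt p: p\in S_0)$. It follows that $I$ has $|S_0|+1$ topological generators $\tau_j$.

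Let $\gamma_1,\ldots,\gamma_{2N-1}$ generate $\Pi$. Lemma \ref{two} gives a surjection $\Pi\to F$. Let $\Gamma$ be the quotient of $F$ by the closed normal subgroup generated by the images of the elements $\gamma_i^{-1}\tau_j(\gamma_i)$. These elements lie in $\Phi(\Pi)$, so $\Gamma$ surjects onto $F/\Phi(F)=(\Z/2\Z)^N$. Hence $\Gamma$ needs $N$ generators, and each $g_j$ is nontrivial in $\Gamma$. The number of relations is at most
\begin{equation*}
N+(2N-1)(|S_0|+1).
\end{equation*}
Since $|S_0|=o(N)$, we may fix $N\geq 3$ so large that this is at most $N^2/4$. By Theorem \ref{GS}, $\Gamma$ is infinite.

The projection $\operatorname{pr}:\Pi\to\Gamma$ agrees with $\operatorname{pr}\circ\tau_j$ on the generators $\gamma_i$, and so everywhere. Thus $\operatorname{pr}\circ\tau=\operatorname{pr}$ for all $\tau\in I$. This means that the subfield $\Omega''\subset\Omega'$ with group $\Gamma$ is stable under $G_\Q$, and that the actions of $\Gamma$ and $G_\Q$ on it commute. Each element of $\Omega''$ is algebraic over $\Q(z)$, so its stabilizer in $G_\Q$ is open. By Galois descent,
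\begin{equation*}
\Omega''=\cL\otimes_\Q\Qbar,\qquad\text{where } \cL=\Omega''\cap\Q((z)).
\end{equation*}
The group $\Gamma$ acts faithfully on $\cL$ with fixed field $\Q(z)$. So $\cL/\Q(z)$ is an infinite Galois extension, and it satisfies (1).

For (2), it is enough to treat an element $x=\sum x_jz^j$ of $\cL$ that is integral over $\Q[z]$. By Lemmas \ref{odd} and \ref{two}, $x$ is $p$-meromorphic. As $\cT_s$ is integrally closed, $x\in\cT_s$ for all $s<1$. An equation of integral dependence for $x$ bounds the Gauss norm $\max_j|x_j|_ps^j$ independently of $s$. The rational numbers $x_j$ are therefore $p$-adically bounded, and $x\in\Z_p[[z]][1/p]$.
\end{proof}

\section{Algebraic Power Series with Small Conjugates}
\label{sseries}

From now on $N$, $T$, and $\cL$ are fixed. By a \emph{layer} we mean a finite Galois subextension $L$ of $\cL/\Q(z)$ that is ramified at every point of $T$. Every finite subset of $\cL$ lies in a layer.

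Let $L$ be a layer with Galois group $G$ of order $r$. Since $L\subset\Q((z))$, it is the function field of a geometrically irreducible nonsingular projective curve $C$ over $\Q$. The function $z$ has $r$ simple zeros $P_\sigma\in C(\Q)$, indexed by $\sigma\in G$ in such a way that $\sigma x\in\Q((z))$ is the expansion of $x\in L$ at $P_\sigma$. If $R$ is the ramification divisor of $z$ and $g$ is the genus of $C$, then
\begin{equation}
\label{genus}
\deg R=Nr,\qquad 2g-2=(N-2)r.
\end{equation}

Put $\rho=1/(17N)$, so that the complex disc $|z|<\rho$ contains no branch point. For a power series $u=\sum u_jz^j$, set
\begin{equation}
\label{norm}
\|u\|^2=\pi\sum_{j\geq 0}|u_j|^2\frac{\rho^{2j+2}}{j+1}.
\end{equation}
This is the integral of $|u|^2$ over the disc $|z|<\rho$. For a constant $B$, let $\cF_B$ be the set of $f\in\cL$ such that, in a layer containing $f$:
\begin{enumerate}
\item[(i)] the differential $f\,dz$ is regular on $C$;
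\item[(ii)] $\sigma f\in\Z[[z]]$ for all $\sigma\in G$;
\item[(iii)] $\frac1r\sum_{\sigma\in G}\|\sigma f\|^2\leq B$.
\end{enumerate}
None of these conditions depends on the choice of layer. The next theorem is the source of all our examples.

\begin{theorem}
\label{series}
For some $B$ the set $\cF_B$ is infinite. For every $B$, it has only finitely many elements of any given degree over $\Q(z)$.
\end{theorem}

It is a familiar idea to apply the geometry of numbers in a class field tower, where the covolume of the ring of integers is at most exponential in its rank (compare \cite{Len}). We apply it to the lattice of N\'eron differentials. The bound on the covolume then comes from the following theorem \cite{Bos}, a proof of which is in \cite[Appendix]{GR}.

\begin{theorem}[Bost]
\label{Bost}
There is an absolute constant $\kappa\geq 1$ such that the stable Faltings height of every $g$-dimensional abelian variety over $\Qbar$ is at least $-g\log\kappa$.
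\end{theorem}

We normalize the Faltings height by the metric $\int|\alpha\wedge\overline\alpha|$; other normalizations only change $\kappa$. If $J$ is an abelian variety over $\Q$, its Faltings height over $\Q$ is at least its stable height. So a generator $\alpha$ of the module of invariant $g$-forms on the N\'eron model of $J$ satisfies
\begin{equation}
\label{covol}
\int_{J(\C)}|\alpha\wedge\overline\alpha|\leq\kappa^{2g}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{series}]
Let $L$ be a layer. Let $\iota:C\to J$ be an embedding of its curve in the Jacobian, defined over $\Q$, and let $\mathcal J$ be the N\'eron model of $J$ over $\Z$. The pullbacks by $\iota$ of the invariant $1$-forms on $\mathcal J$ form a lattice $\Lambda$ of rank $g$ in $H^0(C,\Omega^1_C)$.

We first show that if $\omega=\iota^*\eta\in\Lambda$, then $f=\omega/dz$ satisfies (ii). Fix $\sigma\in G$ and a prime $p$. Let $O$ be the localization of $\Z_p[[z]]$ at the prime ideal $(p)$. It is a discrete valuation ring with uniformizer $p$, and its residue field $\mathbb F_p((z))$ is separable over $\mathbb F_p$. The formation of N\'eron models commutes with such extensions of discrete valuation rings \cite[\S 7.2, Th.~1]{BLR}, so $\mathcal J(O)=J(\Frac O)$. By Theorem \ref{tower}(2), $\sigma$ embeds $L$ in $\Frac O$. Together with $\iota$, this embedding gives a point $\xi\in\mathcal J(O)$. The derivation $d/dz$ preserves $O$, and so defines an $O$-linear map $\Omega^1_{O/\Z}\to O$. This map sends $\xi^*\eta$ to $\sigma f$. Hence $\sigma f\in O$.

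On the other hand, $f$ has poles only above $T$. So $\sigma f$ is integral over $\Q[z,1/\theta]$, where $\theta=\prod_{a\in T}(1-az)$. Since $\theta$ is a unit in $\Z_p[[z]]$ and the ring $\Z_p[[z]][1/p]$ is integrally closed, we get
\begin{equation*}
\sigma f\in O\cap\Z_p[[z]][1/p]=\Z_p[[z]].
\end{equation*}
This holds for all $p$, and $\sigma f$ has rational coefficients. Thus $\sigma f\in\Z[[z]]$.

Next we find many short vectors in $\Lambda$. The Hermitian product $\langle\omega,\omega'\rangle=i\int_{C(\C)}\omega\wedge\overline{\omega'}$ is real on forms defined over $\mathbb R$, so it makes $\Lambda\otimes\mathbb R$ a Euclidean space. By the Riemann bilinear relations, the Gram determinant of $\Lambda$ is the integral in \eqref{covol}. The covolume of $\Lambda$ is therefore at most $\kappa^g$. By averaging, some translate of a cube of side $2\kappa$ contains at least $2^g$ points of $\Lambda$. Subtracting one of these points from each of them, we obtain at least $2^g$ elements $\omega\in\Lambda$ with
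\begin{equation*}
\langle\omega,\omega\rangle\leq 4\kappa^2g\leq 2\kappa^2Nr.
\end{equation*}
The inverse image of $\{|z|<\rho\}$ in $C(\C)$ is a disjoint union of $r$ discs, and on the disc containing $P_\sigma$ we have $\omega=(\sigma f)\,dz$. So $2\sum_\sigma\|\sigma f\|^2\leq\langle\omega,\omega\rangle$, and (iii) holds with $B=\kappa^2N$. This constant does not depend on the layer. Since $g$ is unbounded by \eqref{genus}, the set $\cF_B$ is infinite.

Finally, let $B$ be arbitrary and let $f\neq f'$ be elements of $\cF_B$ of degree at most $e$. In a layer containing both, at least $r/e^2$ elements $\sigma$ fix $f$ and $f'$. The regular differential $(f-f')\,dz$ has $2g-2<Nr$ zeros, so $f\not\equiv f'\pmod{z^{Ne^2}}$. Moreover (iii) gives $\|f\|^2\leq eB$. By (ii) and \eqref{norm}, this leaves finitely many possibilities for $f$ modulo $z^{Ne^2}$, and hence for $f$.
\end{proof}

Fix $B$ for which $\cF=\cF_B$ is infinite. Given a dimension $n\geq 2$, put
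\begin{equation*}
\cU=\{u\in\Z[[z]]\mid \|u\|^2\leq 2nB\}.
\end{equation*}
By \eqref{norm}, \emph{for each $\ell$ the set $\cU$ has finitely many classes modulo $z^\ell$}. Let $\mathbf f=(f_i)$ be a tuple of at most $n$ elements of $\cF$. Choose a layer containing the $f_i$, with curve $C_{\mathbf f}$ and degree $r$, and let
\begin{equation*}
\Sigma_{\mathbf f}=\{P_\sigma\mid \sigma f_i\in\cU\text{ for all }i\}.
\end{equation*}
By (ii) and (iii), each $i$ excludes at most $r/(2n)$ elements $\sigma$. Therefore
\begin{equation}
\label{half}
|\Sigma_{\mathbf f}|\geq r/2.
\end{equation}

\section{Blowups and the Coefficient of the Discriminant}
\label{sblowup}

For the moment let $k$ be any field of characteristic zero. A \emph{marked curve} on a variety $X$ over $k$ is a quadruple $(C,z,\phi,\Sigma)$, where $C$ is an irreducible nonsingular projective curve over $\kbar$, $z:C\to\PP^1$ and $\phi:C\to X_{\kbar}$ are nonconstant morphisms, and $\Sigma$ is a set of simple zeros of $z$ with $|\Sigma|\geq\frac12\deg z$. We always write $r$ for the degree of $z$ and $R$ for its ramification divisor. A family of marked curves is \emph{dense} if the union of the curves $\phi(C)$ is Zariski-dense in $X$. A dense family remains dense if we discard the members that map into a given proper closed subset.

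We will construct marked curves on $\PP^n$ and then lift them. Let $Y$ be a nonsingular projective variety of dimension $n\geq 2$ over $k$. Choose a finite surjective morphism $\psi:Y\to\PP^n$ over $k$, and a hypersurface $\Delta\subset\PP^n$ over whose complement $\psi$ is \'etale. Let $H$ be the pullback of a hyperplane. Choose affine coordinates $x_0,\ldots,x_{n-1}$ on $\PP^n$, defined over $k$, whose origin $o$ is not on $\Delta$. Put
\begin{equation*}
c=2N(1+\deg\Delta).
\end{equation*}

\begin{lemma}
\label{lift}
Let $(C,z,\phi,\Sigma)$ be a marked curve on $\PP^n$ with $\deg R\leq Nr$, $\deg\phi^*\co(1)\leq 2Nr$, and $\phi(\Sigma)\cap\Delta=\emptyset$. Then there are a finite cover $\mu:C'\to C$, \'etale over $\Sigma$, and a morphism $\phi':C'\to Y_{\kbar}$ with $\psi\circ\phi'=\phi\circ\mu$, such that $(C',z\circ\mu,\phi',\mu^{-1}\Sigma)$ is a marked curve on $Y$ with
\begin{equation}
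\label{bounded}
\deg R'\leq cr',\qquad \deg\phi'^*H\leq cr'.
\end{equation}
Lifting each member of a dense family in this way gives a dense family.
\end{lemma}

\begin{proof}
Let $C'$ be the normalization of an irreducible component of $C\times_{\PP^n}Y$ that dominates $C$. Then $r'=r\deg\mu$ and $\deg\phi'^*H\leq 2Nr'$. The map $\mu$ is \'etale outside $\phi^{-1}(\Delta)$, a set of at most $2Nr\deg\Delta$ points disjoint from $\Sigma$. So $\mu^{-1}\Sigma$ consists of at least $r'/2$ simple zeros of $z\circ\mu$, and
\begin{equation*}
\deg R'\leq(\deg R+2Nr\deg\Delta)\deg\mu\leq cr'.
\end{equation*}
The last assertion holds because $\psi(\phi'(C'))=\phi(C)$ and $Y$ is irreducible of dimension $n$.
\end{proof}

The geometric content of Theorem \ref{blowup} is the following.

\begin{proposition}
\label{key}
For every $M>0$ there are a variety $X$, obtained from $Y$ by a finite sequence of blowups of closed points, and a countable dense family of marked curves on $X$, such that:
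\begin{enumerate}
\item Every member satisfies $\deg\phi^*K_X\geq M\deg R+2r$.
\item For each divisor $A$ on $X$ there is a constant $c_A>0$ such that every member satisfies $\deg\phi^*A\leq c_Ar$.
\item Only finitely many of the curves $\phi(C)$ have degree below any given bound with respect to an ample divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\mathbf f=(f_1,\ldots,f_{n-1})\in\cF^{n-1}$, define
\begin{equation*}
\phi_{\mathbf f}=(z,zf_1,\ldots,zf_{n-1}):C_{\mathbf f}\to\PP^n.
\end{equation*}
Since $f_i\,dz$ is regular, the poles of $f_i$ are bounded by $R$. The poles of the coordinates of $\phi_{\mathbf f}$ are thus bounded by $R+z^*(\infty)$, which has degree $(N+1)r\leq 2Nr$. Also $\phi_{\mathbf f}(\Sigma_{\mathbf f})=\{o\}$. By \eqref{genus} and \eqref{half}, $(C_{\mathbf f},z,\phi_{\mathbf f},\Sigma_{\mathbf f})$ is a marked curve to which Lemma \ref{lift} applies.

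This family is dense. Indeed, suppose that $\Theta\in\kbar[x_0,\ldots,x_{n-1}]$ vanishes on all of the curves. Then $\Theta(z,zT_1,\ldots,zT_{n-1})$ is a polynomial over the field $\kbar((z))$ that vanishes on $\cF^{n-1}$. Since $\cF$ is infinite, $\Theta=0$.

Lift each member to $Y$, and denote the lifts simply by $(C,z,\phi,\Sigma)$. Let $Q\in\Sigma$. Then $y=\phi(Q)$ belongs to the finite set $\psi^{-1}(o)$, and the pullbacks of $x_0,\ldots,x_{n-1}$ are local coordinates at $y$. The branch of $\phi$ at $Q$ has the form
\begin{equation}
\label{branch}
x_0=z,\qquad x_i=zu_i(z)\quad(1\leq i\leq n-1),\qquad u_i=\sum_{l\geq 0}u_{i,l}z^l\in\cU.
\end{equation}

Put $X_0=Y$. Suppose that $X_j$ has been constructed, and let $\phi_j$ be the lift of $\phi$ to $X_j$. Let $W_j\subset X_j(\kbar)$ be the union of the sets $\phi_j(\Sigma)$ over the entire family. We claim that $W_j$ is finite. Granting this, we let $X_{j+1}$ be the blowup of $X_j$ at the closed points underlying $W_j$.

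To prove the claim, we show by induction that the point $\phi_j(Q)$, together with a system of local coordinates $x_0,x_1^{(j)},\ldots,x_{n-1}^{(j)}$ at that point, is determined by $y$ and the classes of the $u_i$ modulo $z^j$, and that in these coordinates the branch is
\begin{equation*}
x_0=z,\qquad x_i^{(j)}=u_{i,j}z+u_{i,j+1}z^2+\cdots.
\end{equation*}
For $j=0$ this is \eqref{branch}. If it holds for $j$, then after blowing up $\phi_j(Q)$ the branch passes through the point with local coordinates $x_0$ and $x_i^{(j+1)}=x_i^{(j)}/x_0-u_{i,j}$, and it holds for $j+1$. As $\cU$ has finitely many classes modulo $z^j$, the claim follows.

Let $E_{j+1}$ be the exceptional divisor of $X_{j+1}\to X_j$. Then $K_{X_{j+1}}$ is the pullback of $K_{X_j}$ plus $(n-1)E_{j+1}$. The curve $\phi_{j+1}(C)$ is not contained in $E_{j+1}$, but $\phi_{j+1}(\Sigma)$ is. So $\deg\phi_{j+1}^*E_{j+1}\geq r/2$. Choose $e>0$ such that $K_Y+eH$ is ample. Using \eqref{bounded}, we find that for all $\ell$,
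\begin{equation*}
\deg\phi_\ell^*K_{X_\ell}\geq\deg\phi^*K_Y+\frac{\ell r}{2}\geq\left(\frac{\ell}{2}-ec\right)r.
\end{equation*}
Take $X=X_\ell$ with $\ell\geq 2(M+e)c+4$. Since $\deg R\leq cr$, we obtain (1).

Fix an ample divisor $A_0$ on $X$. The pullback of $H$ to $X$ is big, so some positive multiple of it is linearly equivalent to $A_0+E$ with $E$ effective. Discard the members that map into the support of $E$. Then (2) holds for $A_0$ by \eqref{bounded}. It follows for any $A$, since $e'A_0-A$ is ample for large $e'$.

Finally, the image in $\PP^n$ of the member indexed by $\mathbf f$ is the curve $\phi_{\mathbf f}(C_{\mathbf f})$. Its degree is at least the degree of the function $x_0$ on it, which is $[\Q(z,\mathbf f):\Q(z)]$. So (3) follows from the second assertion of Theorem \ref{series}.
\end{proof}

Now let $k$ be a number field. To pass from curves to points we use the quantitative Chevalley--Weil theorem \cite[Th.~5.1.6]{Vo}, in the following special case.

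\begin{theorem}[Chevalley--Weil]
\label{CW}
Let $C$ be a nonsingular projective curve and $z:C\to\PP^1$ a nonconstant morphism, defined over a number field, with ramification divisor $R$. Then
\begin{equation*}
d(Q)\leq d(z(Q))+h_R(Q)+O(1)
\end{equation*}
for the points $Q$ of bounded degree outside the support of $R$.
\end{theorem}

\begin{lemma}
\label{points}
Let $(C,z,\phi,\Sigma)$ be a marked curve on a nonsingular projective variety $X$ over $k$, and let $S$ be the set of archimedean places. For each integer $\nu\geq 1$ choose $Q_\nu\in C(\kbar)$ with $z(Q_\nu)=1/\nu$, and put $P_\nu=\phi(Q_\nu)$. The points $P_\nu$ have bounded degree and are Zariski-dense in $\phi(C)$. As $\nu\to\infty$:
\begin{enumerate}
\item $h_A(P_\nu)=\left(\frac1r\deg\phi^*A+o(1)\right)\log\nu$ for every divisor $A$ on $X$.
\item $d(P_\nu)\leq\left(\frac1r\deg R+o(1)\right)\log\nu$.
\item If $D$ is an effective divisor not containing $\phi(C)$, and $\phi^*D$ has multiplicity at least $\ell$ at each point of $\Sigma$, then $m_{D,S}(P_\nu)\geq\left(\frac{\ell}{2}-o(1)\right)\log\nu$.
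\end{enumerate}
\end{lemma}

\begin{proof}
Let $k'\supset k$ be a number field over which $C$, $z$, $\phi$, and the points of $\Sigma$ are defined. Then $k(P_\nu)\subset k'(Q_\nu)$ and $[k'(Q_\nu):k']\leq r$. The $Q_\nu$ are distinct and $\phi$ has finite fibers, which gives the density.

We have $h_{z^*(0)}(Q_\nu)=\log\nu+O(1)$. By the quasi-equivalence of heights on a curve, every divisor $E$ on $C$ therefore satisfies
\begin{equation}
\label{quasi}
h_E(Q_\nu)=\left(\frac{\deg E}{r}+o(1)\right)\log\nu.
\end{equation}
This proves (1). The root discriminant of $k(P_\nu)$ is at most that of $k'(Q_\nu)$, and $z(Q_\nu)$ is rational. So (2) follows from Theorem \ref{CW} and \eqref{quasi}.

The numbers $1/\nu$ are integral with respect to the point $0$ of $\PP^1$. Hence the $Q_\nu$ are integral with respect to $z^*(0)$, and so with respect to the reduced divisor $\Sigma\leq z^*(0)$. Thus $m_{\Sigma,S}(Q_\nu)=h_\Sigma(Q_\nu)+O(1)$. Since $\phi^*D\geq\ell\Sigma$, for large $\nu$ we get
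\begin{equation*}
m_{D,S}(P_\nu)\geq\ell\,m_{\Sigma,S}(Q_\nu)+O(1)=\ell\,h_\Sigma(Q_\nu)+O(1).
\end{equation*}
Now (3) follows from \eqref{quasi} and $|\Sigma|\geq r/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{blowup}]
Take the variety $X$ and the family given by Proposition \ref{key}, and let $0<\epsilon\leq 1/c_A$. Every member of the family satisfies
\begin{equation}
\label{margin}
\deg\phi^*K_X-\epsilon\deg\phi^*A-M\deg R\geq r.
\end{equation}
For a fixed member, Lemma \ref{points} then gives
\begin{equation*}
h_{K_X}(P_\nu)-\epsilon h_A(P_\nu)-M\,d(P_\nu)\geq(1-o(1))\log\nu.
\end{equation*}
The points $P_\nu$ have bounded degree, so only finitely many of the constants $c_i$ are involved. The inequality of the theorem therefore holds at $P_\nu$ for all large $\nu$. Consequently the Zariski closure of its set of solutions contains every curve $\phi(C)$, and so equals $X$.
\end{proof}

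\section{Nonsingular Divisors on a Fixed Variety}
\label{sdivisor}

We would like a divisor with high contact along each of the arcs \eqref{branch}. Those arcs all pass through the same few points, so such a divisor would be very singular. We avoid this by using one coordinate to separate the arcs. Only the values of that coordinate at the marked points need to be prescribed, and so its degree does not depend on the order of contact.

\begin{proof}[Proof of Theorem \ref{divisor}]
Take $\psi$, $\Delta$, $H$, the coordinates $x_i$, and the constant $c$ as in Section \ref{sblowup}, with $Y=X$. Since $h_A\leq e\,h_H+O(1)$ for some $e$, and $M$ and the $c_i$ are arbitrary, we may assume that $A=H$. Fix an integer $\ell\geq 4Mc+2$.

Let $\mathcal P$ be the finite set of polynomials of degree less than $\ell$ that are congruent modulo $z^\ell$ to $zu$ for some $u\in\cU$. The $x_{n-1}$-axis is not contained in $\Delta$. So we may choose distinct integers $\lambda(p)$, $p\in\mathcal P$, such that none of the points
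\begin{equation*}
o_p=(0,\ldots,0,\lambda(p))
\end{equation*}
lies on $\Delta$.

We first construct $D$. Let $W$ be the finite reduced subscheme $\bigcup_p\psi^{-1}(o_p)$ of $X$, and let $\mathcal I$ be its ideal sheaf. We take $H$ to be the pullback of the hyperplane at infinity, so that sections of $\co(eH)$ are regular functions near $W$. For large $e$, the sheaf $\mathcal I^\ell(eH)$ is globally generated and its first cohomology group vanishes. So there is $s_0\in H^0(X,\co(eH))$ such that for each $p\in\mathcal P$,
\begin{equation}
\label{contact}
s_0\equiv x_1-p(x_0)\pmod{\mathcal I^\ell}\qquad\text{near }\psi^{-1}(o_p).
\end{equation}
The linear system spanned by $s_0$ and $H^0(X,\mathcal I^\ell(eH))$ has no base points outside $W$. By Bertini's theorem, for a general $s\in H^0(X,\mathcal I^\ell(eH))$ the zero divisor $D$ of $s_0+s$ is nonsingular outside $W$. It is nonsingular along $W$ by \eqref{contact}, since $\ell\geq 2$ and $\psi$ is \'etale there. As $D$ is ample, it is geometrically connected, and hence irreducible.

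Next we construct the curves. Let $\mathbf f=(f_1,\ldots,f_{n-2})\in\cF^{n-2}$; this tuple is nonempty because $n\geq 3$. For $P_\sigma\in\Sigma_{\mathbf f}$, let $p_\sigma\in\mathcal P$ be the polynomial congruent to $z\cdot\sigma f_1$ modulo $z^\ell$. The divisor $Nz^*(\infty)-z^*(0)$ on $C_{\mathbf f}$ has degree $(N-1)r>2g-2$. By the Riemann--Roch theorem, there is a function $y$ on $C_{\mathbf f}$, with poles bounded by $Nz^*(\infty)$, such that
\begin{equation*}
y(P_\sigma)=\lambda(p_\sigma),\qquad \forall P_\sigma\in\Sigma_{\mathbf f}.
\end{equation*}
For $b\in\Z$ define
\begin{equation*}
\phi_{\mathbf f,b}=(z,zf_1,\ldots,zf_{n-2},y+bz):C_{\mathbf f}\to\PP^n.
\end{equation*}
The poles of the coordinates are bounded by $R+Nz^*(\infty)$, which has degree $2Nr$. Each $P_\sigma\in\Sigma_{\mathbf f}$ maps to $o_{p_\sigma}\notin\Delta$. So Lemma \ref{lift} applies to $(C_{\mathbf f},z,\phi_{\mathbf f,b},\Sigma_{\mathbf f})$.

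This family is dense. Suppose that $\sum_j\Theta_j(x_0,\ldots,x_{n-2})x_{n-1}^j$ vanishes on all of its members. Varying $b$ shows that $\Theta_j(z,zf_1,\ldots,zf_{n-2})=0$ for every $j$ and $\mathbf f$. Varying $\mathbf f$ then shows that $\Theta_j=0$, as in the proof of Proposition \ref{key}.

Lift the family to $X$, and discard the members that map into $D$. Let $(C,z,\phi,\Sigma)$ be one of those that remain, and let $Q\in\Sigma$ lie above $P_\sigma$. Then $z$ is a local parameter at $Q$, and $\phi(Q)\in\psi^{-1}(o_{p_\sigma})$. The function $x_1-p_\sigma(x_0)$ pulls back to $z\cdot\sigma f_1-p_\sigma(z)$, which is divisible by $z^\ell$. By \eqref{contact}, $\phi^*D$ has multiplicity at least $\ell$ at $Q$. Lemma \ref{points} and \eqref{bounded} now give
\begin{equation*}
m_{D,S}(P_\nu)-M\,d(P_\nu)-M\,h_H(P_\nu)\geq\left(\frac{\ell}{2}-2Mc-o(1)\right)\log\nu\geq(1-o(1))\log\nu.
\end{equation*}
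As in the proof of Theorem \ref{blowup}, the Zariski closure of the set of solutions of the desired inequality contains every curve $\phi(C)$, and so equals $X$.
\end{proof}

\section{Canonical Degrees of Curves}

We close with the geometric setting of \cite{ACG}. For an irreducible projective curve $C$ of geometric genus $g(C)$, write $\chi(C)=2g(C)-2$.

\begin{theorem}
\label{geometric}
Let $Y$ be a nonsingular projective variety of dimension at least $2$ over an algebraically closed field of characteristic zero, and let $M>0$. There are a variety $X$, obtained from $Y$ by a finite sequence of blowups of points, and curves $C_i\subset X$, $i\in\mathbb N$, with Zariski-dense union, that have the following property. If $A$ is an ample divisor on $X$, then $A.C_i\to\infty$, and for all sufficiently small $\epsilon>0$,
\begin{equation*}
K_X.C_i>M\chi(C_i)+\epsilon A.C_i,\qquad\forall i\in\mathbb N.
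\end{equation*}
\end{theorem}

\begin{proof}
Let the $C_i$ be the distinct curves $\phi(C)$ of Proposition \ref{key}. By part (3) of that proposition, $A.C_i\to\infty$. Suppose that $\phi:C\to C_i$ has degree $e$. The Riemann--Hurwitz formula, applied to $z$ and to $\phi$, gives
\begin{equation*}
\deg R=\chi(C)+2r>e\chi(C_i).
\end{equation*}
Inequality \eqref{margin} holds for $0<\epsilon\leq 1/c_A$, and dividing it by $e$ gives the result.
\end{proof}

In particular $K_X.C_i-M\chi(C_i)\to\infty$. The conjecture recorded in \cite[Conj.~5.2]{CR} predicts that on a nonsingular complex projective surface, $K_X.C-(2+\epsilon)\chi(C)$ is bounded above for every $\epsilon>0$. By Theorem \ref{geometric}, every birational class of surfaces contains a counterexample, and it is no help to replace $2$ by a larger absolute constant.

Two questions are not answered by these examples. First, the variety in Theorem \ref{blowup} and the divisor in Theorem \ref{divisor} depend on $M$. So we do not rule out a uniform inequality whose coefficient depends on the pair $(X,D)$; for varieties of general type, a geometric statement of this kind is \cite[Conj.~1]{ACG}. Second, the varieties in Theorems \ref{blowup} and \ref{geometric} are not minimal. Our method does not decide whether the coefficient $\dim X$ suffices when $D=0$ and $K_X$ is ample.

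\end{document}
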